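\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm,amsmath,booktabs,algorithm,algorithmic,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\prox}{\operatorname{prox}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\SSM}{\mathtt{SSM}}

\begin{document}

\title{On Optimal Black-Box Methods\\ for Heterogeneous Sums of Ridge Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Minimizing a convex function with a $(p-1)$-H\"older continuous gradient takes order $\epsilon^{-2/(3p-2)}$ first-order oracle calls in the worst case. The standard examples, $\ell_p$ regression and support vector machines, are sums of ridge functions. They can be solved faster by smoothing each loss, which requires access to the individual losses. We show that faster rates need no such access. Using only gradients of the whole objective, we minimize $\|Ax-b\|_p^p$ with $\widetilde O(\epsilon^{-1/p})$ calls for every $p\in[3/2,2]$. Up to logarithms this is optimal, even among randomized methods that multiply by $A$ and $A^T$. The classical exponent improves for every $p\in[1,2)$. In particular, any Lipschitz sum of convex ridge functions can be minimized with $\widetilde O(\epsilon^{-3/2})$ subgradients in $\widetilde O(\epsilon^{-1})$ parallel rounds. The number of rounds is optimal up to logarithms for every $p$. All bounds are independent of the dimension and of the number of losses, and they hold for heterogeneous sums with different exponents.
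\end{abstract}

{\small {\bf Keywords:} oracle complexity, ridge functions, H\"older smoothness, smoothing, universal methods}

\section{Introduction}
Consider the convex optimization problem
\begin{equation}\label{eq:problem}
\Phi_*=\min_{x\in\R^d}\ \Phi(x):=F(x)+\Psi(x),\qquad F=\sum_{j\in\cJ}f_j .
\end{equation}
Here $\Psi$ is a known closed convex function with a computable proximal map, which may encode constraints. The function $F$ is a black box: an oracle returns its value and one subgradient $F'(x)$ at any $x\in\R^d$. Norms without a subscript are Euclidean. Given $x_0$ within distance $R$ of a minimizer $x^*$, we seek a point with objective gap at most $\epsilon$.

Suppose each $f_j$ has a H\"older continuous gradient with exponent $p_j-1\in[0,1]$ and constant $M_j$. Grimmer~\cite{Grimmer} showed that Nesterov's universal fast gradient method~\cite{Nesterov15} solves~\eqref{eq:problem} with
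\begin{equation}\label{eq:old}
O\bigg(\sum_{j\in\cJ}\Big(\frac{M_jR^{p_j}}{\epsilon}\Big)^{\frac{2}{3p_j-2}}\bigg)
\end{equation}
oracle calls, for a fixed number of summands. This is optimal over the H\"older classes. His two statistical applications are mixtures of $\ell_p$ regressions and support vector machines, and he notes that doing better on them would take a method tailored to their structure. The known tailored methods open the black box: they evaluate the individual residuals and replace each loss by a smooth one~\cite{Nesterov05,XinDeng}. We show that~\eqref{eq:old} can be beaten on these problems with the original oracle. For $\ell_p$ regression with $p\ge 3/2$, that oracle turns out to be as useful as multiplication by the data matrix.

We assume that each $f_j$ is a \emph{ridge sum}, that is, a finite sum $f_j(x)=\sum_i\phi_{ji}(\ip{a_{ji}}{x})$ with convex losses $\phi_{ji}:\R\to\R$. The method is not given the vectors $a_{ji}$, the losses, or their number. For some $p_j\in[1,2]$ and $M_j>0$, we require
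\begin{equation}\label{eq:class}
|\phi_{ji}'(s)-\phi_{ji}'(t)|\le 3|s-t|^{p_j-1}
\qquad\text{and}\qquad
\sum_i|\ip{a_{ji}}{h}|^{p_j}\le M_j\|h\|^{p_j}
\end{equation}
for all $s,t,h$ and all choices of subgradients, with $0^0=1$. The factor $3$ is a normalization that admits the \emph{power losses} $\phi_{ji}(s)=|s-b_{ji}|^{p_j}$. For power losses, and for arbitrary losses when $p_j=1$, one can take $M_j$ to be the H\"older constant that appears in~\eqref{eq:old} (Lemma~\ref{lem:constants}).

Put $\omega(r)=\sum_jM_jr^{p_j}$ and define $K$ by
\begin{equation}\label{eq:K}
\omega(R/K)=\epsilon,\qquad\text{so that}\qquad K\le\sum_{j\in\cJ}\Big(\frac{M_jR^{p_j}}{\epsilon}\Big)^{1/p_j}.
\end{equation}
The inequality holds because every $p_j\ge1$. In upper bounds we replace $K$ by $\max\{K,2\}$, and $\widetilde O$ hides powers of $\log K$. Our main result concerns the randomized Segment Smoothing Method ($\SSM$) of Section~\ref{sec:prelim}.

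\begin{theorem}\label{thm:main}
Under~\eqref{eq:class}, $\SSM$ returns a point $x$ with $\E\,\Phi(x)-\Phi_*\le\epsilon$ after $O(K\log^4K)$ rounds of parallel oracle calls. The total number of calls is as follows.
\begin{enumerate}
\item[(i)] For arbitrary losses, it is $\widetilde O(K^{3/2})$.
\item[(ii)] For power losses with $p_{\min}:=\min_jp_j>1$, it is $\widetilde O\big(K^{\max\{1,\;5/2-p_{\min}\}}\big)$.
\end{enumerate}
The hidden constants and logarithmic powers are absolute in (i) and depend only on $p_{\min}$ in (ii).
\end{theorem}

So when every $p_j\ge3/2$, a mixture $\sum_j\|A_jx-b_j\|_{p_j}^{p_j}$ is minimized with
\begin{equation}\label{eq:new}
\widetilde O\bigg(\sum_{j\in\cJ}\Big(\frac{M_jR^{p_j}}{\epsilon}\Big)^{1/p_j}\bigg)
\end{equation}
gradients. The individual rates still add as in~\eqref{eq:old}, but each exponent with $p_j<2$ is smaller. The next result shows that the quantity $K$ cannot be improved.

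\begin{theorem}\label{thm:lower}
Fix $(M_j,p_j)_{j\in\cJ}$, $R$, $\epsilon$ and an integer $N$. There is a distribution over problems with $f_j(x)=\|A_jx-b_j\|_{p_j}^{p_j}$ satisfying~\eqref{eq:class}, $\Psi=0$ and $\|x_0-x^*\|=R$ with the following property. Every randomized method that knows the $b_j$ and makes at most $N$ products with the matrices $A_j,A_j^T$, in at most $K/20-2$ adaptive rounds, has expected objective gap at least $2\epsilon$.
\end{theorem}

A first-order oracle call can be simulated by two successive rounds of products. Hence, up to logarithms, the number of rounds in Theorem~\ref{thm:main} is optimal for all exponents, and the number of calls in (ii) is optimal when $p_{\min}\ge3/2$. Neither theorem hides any dependence on $|\cJ|$. Table~\ref{tab} compares the bounds for a single exponent. For $p_{\min}<3/2$, and for general losses, our upper and lower bounds on the total number of calls do not match, and we leave that gap open.

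\begin{table}[h]\centering
\begin{tabular}{lccccc}
\toprule
$p$ & $1$ & $5/4$ & $3/2$ & $7/4$ & $2$\\
\midrule
Calls, universal fast gradient method~\cite{Nesterov15,Grimmer} & $2$ & $8/7$ & $4/5$ & $8/13$ & $1/2$\\
Calls, Theorem~\ref{thm:main} & $3/2$ & $1$ & $2/3$ & $4/7$ & $1/2$\\
Rounds, Theorem~\ref{thm:main} & $1$ & $4/5$ & $2/3$ & $4/7$ & $1/2$\\
Lower bound on calls and rounds, Theorem~\ref{thm:lower} & $1$ & $4/5$ & $2/3$ & $4/7$ & $1/2$\\
\bottomrule
\end{tabular}
\caption{Exponents of $1/\epsilon$ for minimizing $\|Ax-b\|_p^p$ with a first-order oracle.}\label{tab}
\end{table}

The method averages $F$ over a single segment $[u-w,u+w]$. This smooths all the losses at once, the loss with vector $a$ at width $|\ip{a}{w}|$. A good $w$ depends on the hidden data, so we let $w$ follow a random walk whose steps are the observed changes in the gradient. A convex potential of this walk then pays for all the curvature the method meets. To reach~\eqref{eq:new}, we also use momentum at every dyadic time lag. This makes acceleration tolerate the errors of a recursive gradient estimator with batches of polylogarithmic size.

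\paragraph{Outline.} The rest of this section treats growth conditions, unknown parameters and earlier work. Section~\ref{sec:prelim} defines the method, Section~\ref{sec:applications} gives applications, and Section~\ref{sec:theory} contains the proofs of the theorems.

\subsection{Guarantees Under Growth Bounds}
Restarting gives the corresponding improvement when the objective grows away from its solution set $X^*$.

\begin{theorem}\label{thm:growth}
Suppose also that $\Phi(x)-\Phi_*\ge\mu\operatorname{dist}(x,X^*)^{\bar p}$ for all $x$, where $\mu>0$ and $\bar p\ge2$. Then Theorem~\ref{thm:main} holds from any $x_0\in\operatorname{dom}\Psi$ with $R=(\epsilon/\mu)^{1/\bar p}$ in~\eqref{eq:K}, at the cost of a factor $O\big(\log(2+(\Phi(x_0)-\Phi_*)/\epsilon)\big)$.
\end{theorem}

\subsection{Guarantees Without Knowledge of the Summands}
Given $\epsilon$ and $R$, the method depends on the problem only through a horizon $T$, a batch size $q$, and a choice between two gradient estimators. The analysis takes $T$ to be a power of two and needs only a lower bound on $q$. So one can try, for $k=1,2,\dots$, both estimators and all powers of two with $Tq=2^k$, keeping the point with the best objective value. This attains the call counts of Theorem~\ref{thm:main} with one more logarithmic factor, and it needs no $M_j$, $p_j$ or $|\cJ|$. When the roughest summand is very small, \eqref{eq:old} can still be the better bound. Interleaving the two methods attains the minimum.

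\subsection{Related Works}

\paragraph{Black-box methods.}
Universal methods for H\"older classes and their sums were developed in~\cite{Nesterov15,Lan,Grimmer}, and their constants were recently sharpened in~\cite{ZollGrimmer}. Over these classes in high dimension, neither randomization nor polynomially many parallel calls improves the exponent in~\eqref{eq:old}~\cite{DG20}. Faster rates are known when the feasible set is small compared with the unit ball of the smoothness norm~\cite{MBGM}. Our gain comes from the objective and holds on Euclidean balls. Randomized smoothing~\cite{DBW} takes order $d^{1/4}/\epsilon$ rounds on Lipschitz functions. Diakonikolas and Guzm\'an~\cite{DG24} reduce the number of rounds for piecewise linear functions with polynomially many pieces. Both leave the total number of calls at order $\epsilon^{-2}$ or more. We know of no earlier dimension-free black-box bound with a smaller exponent than~\eqref{eq:old} for the class~\eqref{eq:class}.

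\paragraph{Methods that use the data.}
Nesterov's smoothing~\cite{Nesterov05} solves $\ell_1$ regression with $O(1/\epsilon)$ matrix-vector products. Xin and Deng~\cite{XinDeng} recently pursued the same approach for $\ell_p$ regression, using the smoothed losses of~\cite{BCLL}. These methods differentiate a modified objective, which the oracle in~\eqref{eq:problem} does not provide.

\paragraph{Borrowed tools.}
The outer iteration combines optimistic mirror descent~\cite{RS} with a variant of the anytime online-to-batch conversion~\cite{Cutkosky}. Convexity inequalities at several lags are the basis of Zames--Falb multipliers~\cite{ZF,LRP}. The potential in Lemma~\ref{lem:walk} is modeled on the analysis of AdaGrad~\cite{DHS}, and its Gaussian comparison is the one behind the little Grothendieck inequality. Recursive gradient estimators on nested or binary-tree schedules appear in~\cite{ZXG,AFKT}. The map $V$ and the shifted Young inequality in Section~\ref{sec:power} are standard in the study of the $p$-Laplacian~\cite{AF,DE}. The lower bound combines a classical chain construction~\cite{Nemirovski} with a reduction to Krylov methods in the spirit of~\cite{Chewi}.

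\section{Preliminaries and the Segment Smoothing Method}\label{sec:prelim}
We index all losses of all summands by a single index $i$, with data $\phi_i,a_i,p_i$, and call each such index a \emph{row}. For $h\in\R^d$ write $h^{(i)}=\ip{a_i}{h}$. The oracle $F'$ is any measurable selection of subgradients. By the sum rule, $F'(x)$ is a combination of the $a_i$ with coefficients in $\partial\phi_i(x^{(i)})$, and we fix these coefficients measurably. The letter $C$ and the symbols $\lesssim$, $\asymp$ involve absolute constants unless stated otherwise. When a row is fixed, we write $p$ for $p_i$.

For $a,r\ge0$ define $\gamma_p(a,r)=(a+r)^{p-2}r^2$, with $\gamma_p(0,0)=0$. This function is nonincreasing in $a$ and increasing in $r$. It is within a factor two of $a^{p-2}r^2$ when $0<r\le a$, and of $r^p$ when $r\ge a$. It also satisfies
\begin{equation}\label{eq:doubling}
\gamma_p(a,r+r')\le4\gamma_p(a,r)+4\gamma_p(a,r').
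\end{equation}
Set
\[
H(h)=\sum_i|h^{(i)}|^{p_i},\qquad \Gamma(w,h)=\sum_i\gamma_{p_i}(|w^{(i)}|,|h^{(i)}|).
\]
By~\eqref{eq:class}, $H(h)\le\omega(\|h\|)$ and
\begin{equation}\label{eq:upper}
F(x+h)\le F(x)+\ip{F'(x)}{h}+3H(h).
\end{equation}
With $\theta$ uniform on $[-1,1]$, define
\[
G(u,w)=\E_\theta F(u+\theta w),\qquad g(u,w)=\E_\theta F'(u+\theta w),\qquad c(u,w)=\E_\theta\,\theta F'(u+\theta w).
\]
The function $G$ is jointly convex, and $(g,c)$ is a subgradient of it. Jensen's inequality and~\eqref{eq:upper} give
\begin{equation}\label{eq:bias}
F(u)\le G(u,w)\le F(u)+3H(w).
\end{equation}
The following lemma takes the place of the inexact quadratic upper bound used for universal methods.

\begin{lemma}\label{lem:smooth}
For all $u,w,h,k\in\R^d$,
\[
G(u+h,w+k)\le G(u,w)+\ip{g(u,w)}{h}+\ip{c(u,w)}{k}+C\,\Gamma(w,h)+C\,\Gamma(w,k).
\]
\end{lemma}
\begin{proof}
Fix a row. Let $a=|w^{(i)}|$, $\Delta=|h^{(i)}|+|k^{(i)}|$ and $y_\theta=u^{(i)}+\theta w^{(i)}$. Let $\nu$ be the second derivative of $\phi_i$ as a measure. By~\eqref{eq:class}, $\nu$ gives mass at most $3l^{p-1}$ to a closed interval of length $l$. For fixed $\theta$, the linearization error of this row is at most
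\[
\Delta\cdot\nu([y_\theta-\Delta,y_\theta+\Delta])\le6\Delta^p .
\]
If $0<\Delta\le a$, each point lies in $[y_\theta-\Delta,y_\theta+\Delta]$ with probability at most $\Delta/a$. By Fubini's theorem, the mean error is then at most
\[
\frac{\Delta^2}{a}\,\nu([u^{(i)}-2a,u^{(i)}+2a])\le12a^{p-2}\Delta^2 .
\]
So the mean error is always at most $24\gamma_p(a,\Delta)$. Apply~\eqref{eq:doubling} and sum over the rows.
\end{proof}

The method runs in epochs. Its inputs are $R$, a power of two $T\ge2$, a batch size $q$ and a tolerance $\delta>0$. With $C_0$ a sufficiently large absolute constant, set
\begin{equation}\label{eq:params}
m=1+\log_2T,\qquad \Lambda=\frac{T}{4m},\qquad L=\frac{C_0m^2\delta T^2}{R^2},\qquad \eta=\frac{\Lambda}{2L}.
\end{equation}
For $t\ge1$, let $\cL(t)=\{1,2,4,\dots,\ell(t)\}$ be the set of powers of two that divide $t$.

\begin{algorithm}[h]
\caption{One epoch of the Segment Smoothing Method ($\SSM$)}\label{alg}
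\begin{algorithmic}[1]
\STATE \textbf{Initialization}: Given $u_0\in\operatorname{dom}\Psi$ and $v_0\in\R^d$, set $w_0=w_1=0$ and $\hat g_0=F'(u_0)$.
\FOR{$t=1,\dots,T$}
\STATE $z_t=\prox_{\eta\Psi}(v_{t-1}-\eta\hat g_{t-1})$.
\STATE $u_t=\big(z_t+\Lambda\sum_{k\in\cL(t)}u_{t-k}\big)\big/\big(1+\Lambda|\cL(t)|\big)$.
\STATE Compute an estimate $\hat g_t$ of $g(u_t,w_t)$ by~\eqref{eq:direct} or~\eqref{eq:recursive}.
\STATE $v_t=\prox_{\eta\Psi}(v_{t-1}-\eta\hat g_t)$.
\STATE $h_t=(\hat g_t-\hat g_{t-1})/L$ and $w_{t+1}=w_t+\sigma_th_t$, with $\sigma_t$ a fresh uniform sign.
\ENDFOR
\STATE \textbf{return} $\bar u=\frac1T\sum_{t=1}^Tu_t$.
\end{algorithmic}
\end{algorithm}

For arbitrary losses we use the \emph{direct estimator}. It draws a fresh $U$ uniform on $[0,1]$ and sets
\begin{equation}\label{eq:direct}
\hat g_t=\frac1q\sum_{k=1}^qF'(u_t+\theta_kw_t),\qquad\theta_k=-1+\frac{2(k-U)}{q}.
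\end{equation}
For power losses with $p_{\min}>1$ we use the \emph{recursive estimator}. It draws fresh independent $\theta_1,\dots,\theta_q$ uniform on $[-1,1]$ and sets, with $s=t-\ell(t)$,
\begin{equation}\label{eq:recursive}
\hat g_t=\hat g_s+\frac1q\sum_{k=1}^q\big[F'(u_t+\theta_kw_t)-F'(u_s+\theta_kw_s)\big].
\end{equation}
In both cases an iteration is one round of at most $2q$ oracle calls.

The full method runs $m$ epochs, each with $v_0=x_0$. The first epoch starts from the point $u_0=\prox_{\Psi/L}(x_0-F'(x_0)/L)$. Each later epoch takes the previous output as its $u_0$.

\section{Motivating Applications}\label{sec:applications}
We first check that our bounds and~\eqref{eq:old} can be compared with the same constants.

\begin{lemma}\label{lem:constants}
Let $f$ be a ridge sum whose subgradients satisfy $\|f'(x)-f'(y)\|\le M\|x-y\|^{p-1}$, with $M>0$. If $p=1$, or if $f(x)=\|Ax-b\|_p^p$, then $f$ has a representation satisfying~\eqref{eq:class} with constant $M$.
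\end{lemma}
\begin{proof}
For $f(x)=\|Ax-b\|_p^p$, divide $f(sh)\le f(0)+s\ip{f'(0)}{h}+Ms^p\|h\|^p/p$ and the same bound for $-h$ by $s^p$. Adding them and letting $s\to\infty$ gives $\|Ah\|_p^p\le M\|h\|^p$.

For $p=1$, convexity gives $f(sh)+f(-sh)-2f(0)\le Ms\|h\|$. Dividing by $s$ and letting $s\to\infty$ gives $\sum_i\kappa_i|h^{(i)}|\le M\|h\|$, where $\kappa_i=\sup\phi_i'-\inf\phi_i'$ and rows with $a_i=0$ are omitted. Rescale each row with $\kappa_i>0$ so that $\kappa_i=3$. These rows then contribute at most $M\|h\|/3$ to~\eqref{eq:class}. The other losses are affine, so their vectors can be rescaled to be arbitrarily short.
\end{proof}

\paragraph{Mixtures of $\ell_p$ regressions.}
Data sets with different noise distributions lead to the likelihood objective $\sum_j\|A_jx-b_j\|_{p_j}^{p_j}$ studied in~\cite{Grimmer}. When all $p_j\ge3/2$, Theorems~\ref{thm:main} and~\ref{thm:lower} determine its dimension-free oracle complexity up to logarithms. For a single exponent $p<3/2$, we obtain $\widetilde O(\epsilon^{-(5-2p)/(2p)})$ calls. This exponent is smaller than $2/(3p-2)$, because $6p^2-15p+10>0$ for all $p$.

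\paragraph{Support vector machines.}
Let $F(x)=\sum_i\max\{0,1-\ip{a_i}{x}\}+\frac\lambda2\|x\|^2$, where the sum of hinge losses is $M$-Lipschitz. Both terms are ridge sums. Theorem~\ref{thm:growth} applies with $\bar p=2$ and $K=O(1+M/\sqrt{\lambda\epsilon})$. Up to logarithms, it gives
\[
1+\Big(\frac{M^2}{\lambda\epsilon}\Big)^{3/4}
\]
subgradient calls. The bound in~\cite{Grimmer} has leading term of order $M^2/(\lambda\epsilon)$. The third application in~\cite{Grimmer}, projection onto a spectrahedron, is in general not a ridge sum and is not covered here.

\paragraph{Lagrangian duals of linear programs.}
The dual of $\max\{c^Ty: Ay\le b,\ 0\le y\le1\}$ minimizes $\ip{b}{x}+\sum_i\max\{0,c_i-\ip{a_i}{x}\}$ over prices $x\ge0$, where the $a_i$ are the columns of $A$. A subgradient is the total supply minus the total demand at prices $x$. By Theorem~\ref{thm:main}(i), a coordinator who sees only this total finds $\epsilon$-optimal prices with $\widetilde O((MR/\epsilon)^{3/2})$ queries, where $M$ is the Lipschitz constant of the dual objective. The queries may include negative prices. The subgradient method's guarantee is of order $(MR/\epsilon)^2$.

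\section{Convergence Theory}\label{sec:theory}
We analyze one epoch with $u_0$ and $v_0$ fixed, under the assumption $\delta\ge\omega(R/T)$. Since all $p_j\le2$, this assumption gives
\begin{equation}\label{eq:Hbound}
H(h)\le\delta\big(1+T^2\|h\|^2/R^2\big)\qquad\text{for all }h.
\end{equation}
All iterates of the epoch are bounded random variables, so the expectations below are finite. Let $\mathcal F_t$ contain all randomness drawn before $\sigma_t$. Then $u_t$ and $w_t$ are $\mathcal F_t$-measurable and $(w_t)$ is a martingale. Put
\[
S=L\sum_{t=1}^T\E\|h_t\|^2=L\,\E\|w_{T+1}\|^2,\qquad
\lambda_i=\big(\E|w_{T+1}^{(i)}|^2\big)^{1/2},\qquad \cH=\sum_i\lambda_i^{p_i}.
\]
The first lemma bounds the total curvature met along the walk in terms of its final size.

\begin{lemma}\label{lem:walk}
For all $t\le T+1$,
\begin{equation}\label{eq:calH}
\E H(w_t)\le\cH\le2\delta+\frac{2S}{C_0m^2}.
\end{equation}
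For any fixed family of intervals $[s,t]\subseteq[0,T+1]$ with integer endpoints and disjoint interiors,
\begin{equation}\label{eq:walk}
\sum_{[s,t]}\E\,\Gamma(w_s,w_t-w_s)\lesssim m\cH .
\end{equation}
Consequently,
\begin{equation}\label{eq:walk2}
\sum_{t=1}^T\E\big[\Gamma(w_t,h_t)+\Gamma(w_{t-1},h_t)\big]\lesssim m\cH .
\end{equation}
\end{lemma}
\begin{proof}
Second moments of a martingale increase with time, so Jensen's inequality gives $\E H(w_t)\le\cH$. Let $Z$ be a centered Gaussian vector with the same covariance as $w_{T+1}$. Then $\E|Z^{(i)}|^{p_i}\ge\frac2\pi\lambda_i^{p_i}$ and $\E\|Z\|^2=S/L$. Applying~\eqref{eq:Hbound} to $Z$ and using~\eqref{eq:params} proves~\eqref{eq:calH}.

For~\eqref{eq:walk}, fix a row with $\lambda=\lambda_i>0$; the other rows contribute nothing. Let $\psi$ be the even convex function with $\psi(0)=0$ and $\psi''(y)=(\lambda/T+|y|)^{p-2}$. For all $y$ and $\Delta$,
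\[
\gamma_p(|y|,|\Delta|)\le4\big[\psi(y+\Delta)-\psi(y)-\psi'(y)\Delta\big]+(\lambda/T)^p .
\]
Indeed, the bracket is at least $\frac12(\lambda/T+|y|+|\Delta|)^{p-2}\Delta^2$, which suffices when $|y|+|\Delta|\ge\lambda/T$. Otherwise the last term suffices. Take $y=w_s^{(i)}$ and $\Delta=w_t^{(i)}-w_s^{(i)}$. The linear term has mean zero, and $\E\psi(w_t^{(i)})$ is nondecreasing in $t$. So this row contributes at most $4\E\psi(w_{T+1}^{(i)})+2\lambda^p$ to~\eqref{eq:walk}. Splitting the integral of $\psi''$ at $\lambda$ gives
\[
\psi'(r)\le(2\lambda)^{p-1}\log(1+T)+\lambda^{p-2}r\qquad(r\ge0).
\]
Hence $\E\psi(w_{T+1}^{(i)})\lesssim m\lambda^p$, which proves~\eqref{eq:walk}.

Finally, $\Gamma(w_t,h_t)=\Gamma(w_t,w_{t+1}-w_t)$, and~\eqref{eq:doubling} gives
\[
\Gamma(w_{t-1},h_t)\le4\Gamma(w_{t-1},w_{t+1}-w_{t-1})+4\Gamma(w_{t-1},w_t-w_{t-1}).
\]
Applying~\eqref{eq:walk} to even and odd $t$ separately proves~\eqref{eq:walk2}.
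\end{proof}

Write $g_t=g(u_t,w_t)$, and let $e_t=\hat g_t-g_t$ be the estimation error, so $e_0=0$. Define the linearization gap
\[
D_t(x)=G(x,w_t)-G(u_t,w_t)-\ip{g_t}{x-u_t}\ge0 .
\]
Let $\cI=\{[t-k,t]:1\le t\le T,\ k\in\cL(t)\}$ be the set of dyadic subintervals of $[0,T]$. It is the union of $m$ partitions of $[0,T]$, one for each length. The analysis compares the two quantities
\begin{align*}
\cD&=\E\Big[\sum_{t=1}^TD_t(x^*)+\Lambda\sum_{[s,t]\in\cI}D_t(u_s)\Big],\\
\cE&=\E\sum_{t=1}^T\Big[\ip{e_t}{x^*-z_t}+\frac\Lambda2\ip{e_t-e_{t-1}}{h_t}\Big].
\end{align*}
The first is the total slack in the convexity inequalities that we use. The second is the total effect of the estimation errors.

\begin{lemma}\label{lem:errors}
The bound $\cE\le\frac12\cD+CmT\cH$ holds, with an absolute constant $C$ independent of $C_0$, in each of the following cases.
\begin{enumerate}
\item[(i)] The direct estimator is used and $q\ge\sqrt T$.
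\item[(ii)] The losses are power losses with $p_{\min}>1$, the recursive estimator is used, and
\[
q\ge C(p_{\min})\,m^{2+3/(p_{\min}-1)}\,T^{(3/2-p_{\min})_+}
\]
for a sufficiently large constant $C(p_{\min})$.
\end{enumerate}
\end{lemma}

We prove this lemma in Sections~\ref{sec:general} and~\ref{sec:power}. It yields the following contraction.

\begin{theorem}\label{thm:epoch}
Suppose $\delta\ge\omega(R/T)$. In either case of Lemma~\ref{lem:errors}, for any minimizer $x^*$,
\[
\E\,\Phi(\bar u)-\Phi_*\le\frac14\big(\Phi(u_0)-\Phi_*\big)+Cm^3\delta\Big(1+\frac{\|v_0-x^*\|^2}{R^2}\Big).
\]
\end{theorem}
\begin{proof}
\emph{Regret.} The optimality conditions for $v_t$ and $z_t$ give
\begin{align*}
2\eta\big[\ip{\hat g_t}{v_t-x^*}+\Psi(v_t)-\Psi(x^*)\big]&\le\|v_{t-1}-x^*\|^2-\|v_t-x^*\|^2-\|v_t-v_{t-1}\|^2,\\
2\eta\big[\ip{\hat g_{t-1}}{z_t-v_t}+\Psi(z_t)-\Psi(v_t)\big]&\le\|v_t-v_{t-1}\|^2-\|z_t-v_t\|^2 .
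\end{align*}
Add these to $2\eta\ip{\hat g_t-\hat g_{t-1}}{z_t-v_t}\le\eta^2L^2\|h_t\|^2+\|z_t-v_t\|^2$ and sum over $t$. Since $\eta=\Lambda/(2L)$,
\begin{equation}\label{eq:regret}
\E\sum_{t=1}^T\big[\ip{\hat g_t}{z_t-x^*}+\Psi(z_t)-\Psi(x^*)\big]\le\frac L\Lambda\|v_0-x^*\|^2+\frac{\Lambda S}4 .
\end{equation}

\emph{Objective values.} Let $P_t=G(u_t,w_t)+\Psi(u_t)-\Phi_*$. By~\eqref{eq:bias}, $P_t\ge\Phi(u_t)-\Phi_*\ge0$, and $P_0=\Phi(u_0)-\Phi_*$. The definition of $u_t$ and the convexity of $\Psi$ give
\begin{equation}\label{eq:z}
z_t=u_t+\Lambda\sum_{k\in\cL(t)}(u_t-u_{t-k}),\qquad
\Psi(z_t)\ge\Psi(u_t)+\Lambda\sum_{k\in\cL(t)}\big(\Psi(u_t)-\Psi(u_{t-k})\big).
\end{equation}
By~\eqref{eq:bias},
\[
\ip{g_t}{u_t-x^*}+\Psi(u_t)-\Psi(x^*)\ge P_t+D_t(x^*)-3H(w_t).
\]
For $[s,t]\in\cI$ we have the identity
\[
\ip{g_t}{u_t-u_s}+\Psi(u_t)-\Psi(u_s)=P_t-P_s+D_t(u_s)-\big[G(u_s,w_t)-G(u_s,w_s)\big].
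\]
By Lemma~\ref{lem:smooth} and the martingale property, the last bracket has mean at most $C\,\E\,\Gamma(w_s,w_t-w_s)$. Over each of the $m$ partitions in $\cI$, these means sum to at most $Cm\cH$ by~\eqref{eq:walk}, and the differences $P_t-P_s$ sum to $P_T-P_0\ge-P_0$. Substitute these bounds and~\eqref{eq:z} into~\eqref{eq:regret}, using $\Lambda m=T/4$:
\begin{equation}\label{eq:first}
\sum_{t=1}^T\E P_t+\cD\le\frac T4P_0+\frac L\Lambda\|v_0-x^*\|^2+\frac{\Lambda S}4+CmT\cH+\E\sum_{t=1}^T\ip{e_t}{x^*-z_t}.
\end{equation}

\emph{Gradient changes.} Put $k=w_t-w_{t-1}$ and $c=c(u_{t-1},w_{t-1})$. Using the convexity of $G$ twice,
\begin{align*}
G(u_{t-1}+h_t,w_t)&\ge G(u_{t-1},w_t)-D_t(u_{t-1})+\ip{g_t}{h_t}\\
&\ge G(u_{t-1},w_{t-1})+\ip{c}{k}-D_t(u_{t-1})+\ip{g_t}{h_t}.
\end{align*}
Comparing with Lemma~\ref{lem:smooth} at $(u_{t-1},w_{t-1})$ gives
\[
\ip{g_t-g_{t-1}}{h_t}\le D_t(u_{t-1})+C\,\Gamma(w_{t-1},h_t)+C\,\Gamma(w_{t-1},w_t-w_{t-1}).
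\]
Since $L\|h_t\|^2=\ip{\hat g_t-\hat g_{t-1}}{h_t}$, Lemma~\ref{lem:walk} now gives
\begin{equation}\label{eq:second}
\Lambda S\le\cD+CT\cH+\Lambda\,\E\sum_{t=1}^T\ip{e_t-e_{t-1}}{h_t}.
\end{equation}

\emph{Conclusion.} Add half of~\eqref{eq:second} to~\eqref{eq:first} and apply Lemma~\ref{lem:errors}. The terms in $\cD$ cancel, leaving
\[
\sum_{t=1}^T\E P_t+\frac{\Lambda S}4\le\frac T4P_0+\frac L\Lambda\|v_0-x^*\|^2+C'mT\cH,
\]
where $C'$ is absolute and independent of $C_0$. By~\eqref{eq:calH}, $C'mT\cH\le2C'mT\delta+8C'\Lambda S/C_0$. For $C_0\ge32C'$, the last term is absorbed by the left side. Divide by $T$, note that $L/(\Lambda T)=4C_0m^3\delta/R^2$, and use the convexity of $\Phi$.
\end{proof}

\subsection{Proof of the Main Guarantees (Theorems~\ref{thm:main} and~\ref{thm:growth})}
Let $C_1$ be a large absolute constant. Choose $T$ to be the least power of two with $T\ge C_1m^3K$, and set $\delta=\epsilon/(C_1m^3)$. Then $T=O(K\log^3K)$. Since every $p_j\ge1$, we have $\omega(R/T)\le\epsilon K/T\le\delta$. Take the least $q$ allowed by Lemma~\ref{lem:errors}.

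For Theorem~\ref{thm:main}, consider the first starting point $u_0$. By~\eqref{eq:upper} and~\eqref{eq:Hbound}, with $C_0\ge6$,
\[
\Phi(u_0)\le3\delta+\Big[F(x_0)+\ip{F'(x_0)}{u_0-x_0}+\Psi(u_0)+\frac L2\|u_0-x_0\|^2\Big]\le3\delta+\Phi_*+\frac{LR^2}2 .
\]
The second inequality holds because $u_0$ minimizes the bracket. So the initial gap is $O(m^2\delta T^2)$. Apply Theorem~\ref{thm:epoch} to each epoch, conditionally on its start. Since $4^{-m}\le T^{-2}$, the expected gap after $m$ epochs is $O(m^3\delta)$, which is at most $\epsilon$ for large $C_1$. The method uses $O(mT)$ rounds and $O(mTq)$ calls, which are the stated bounds.

For Theorem~\ref{thm:growth}, start each epoch with $u_0=v_0$ equal to the previous output, beginning at $x_0$. Let $x^*$ be the minimizer nearest to $v_0$ and let $\Delta=\Phi(v_0)-\Phi_*$. The growth bound gives $\|v_0-x^*\|^2/R^2\le(\Delta/\epsilon)^{2/\bar p}\le1+\Delta/\epsilon$. For large $C_1$, Theorem~\ref{thm:epoch} bounds the next expected gap by
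\[
\frac\Delta4+\frac\epsilon8\Big(2+\frac\Delta\epsilon\Big)=\frac38\Delta+\frac\epsilon4 .
\]
After $n$ epochs, the expected gap is at most $(3/8)^n(\Phi(x_0)-\Phi_*)+2\epsilon/5$. \qed

\subsection{Proof of the Error Bound for Arbitrary Losses (Lemma~\ref{lem:errors}(i))}\label{sec:general}
The direct estimator is unbiased given the past, so $\E\ip{e_t}{x^*-z_t}=0$. Write $e_t=\sum_ie_{t,i}a_i$, where $e_{t,i}$ is the quadrature error of row $i$.

If $w_t^{(i)}\ne0$, the coefficient of $a_i$ in $F'(u_t+\theta w_t)$ is monotone in $\theta$, with total variation at most $6|w_t^{(i)}|^{p-1}$. The rule~\eqref{eq:direct} has one node in each of $q$ equal subintervals, so $|e_{t,i}|\le6|w_t^{(i)}|^{p-1}/q$. If $w_t^{(i)}=0$, then $e_{t,i}=0$ when $p>1$, and $|e_{t,i}|\le3$ when $p=1$. In all cases, for every $h$,
\[
|e_{t,i}|\,|h^{(i)}|\lesssim\gamma_p(|w_t^{(i)}|,|h^{(i)}|)+|w_t^{(i)}|^p/q^2 .
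\]
When $|h^{(i)}|\le|w_t^{(i)}|$, this is the inequality of arithmetic and geometric means. Otherwise the left side is at most $6|h^{(i)}|^p$.

Summing over the rows gives $|\ip{e_t}{h}|\lesssim\Gamma(w_t,h)+H(w_t)/q^2$ for every $h$. Apply this to $e_t$ and $e_{t-1}$ with $h=h_t$. By Lemma~\ref{lem:walk} and $q^2\ge T$,
\[
\cE\lesssim\Lambda\big(m\cH+T\cH/q^2\big)\lesssim T\cH .\tag*{\qed}
\]

\subsection{Proof of the Error Bound for Power Losses (Lemma~\ref{lem:errors}(ii))}\label{sec:power}
In this subsection, constants may depend on $p_{\min}$. Errors of the recursive estimator persist over many iterations, so they are correlated with later iterates. We bound them row by row, in a metric that $\cD$ controls at every time scale.

\paragraph{Step 1: decomposing the error.}
Let $r_t=e_t-e_{t-\ell(t)}$ be the fresh sampling error at time $t$. Unrolling~\eqref{eq:recursive} shows that $e_\tau$ is the sum of the $r_t$ for which $\tau$ lies in the window
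\[
W_t=\{t,t+1,\dots,t+\ell(t)-1\}\cap[1,T].
\]
With the convention $h_{2T}=0$, it follows that
\begin{equation}\label{eq:Edecomp}
\cE=\E\sum_{t=1}^T\Big\langle r_t,\ \sum_{\tau\in W_t}(x^*-u_\tau)-\sum_{\tau\in W_t}(z_\tau-u_\tau)+\frac\Lambda2\big(h_t-h_{t+\ell(t)}\big)\Big\rangle .
\end{equation}
Let $I_t=[t-\ell(t),t+\ell(t)]\cap[0,T]$. For $t<T$ these are the distinct members of $\cI$ of length at least two, and $I_T=[0,T]$. For $t<T$, the window $W_t$ contains no multiple of $2\ell(t)$. So~\eqref{eq:z} telescopes at each lag:
\[
\sum_{\tau\in W_t}(z_\tau-u_\tau)=\Lambda\sum_{k\in\cL(t)}\big(u_{t+\ell(t)-k}-u_{t-k}\big).
\]
Thus the middle sum in~\eqref{eq:Edecomp} is $\Lambda$ times a sum of at most $m$ differences $u_\tau-u_{\tau'}$ with $\tau,\tau'\in I_t$. By~\eqref{eq:z}, this is also true for $t=T$.

\paragraph{Step 2: a metric for each row.}
Fix a row, with loss $\phi_i(s)=|s-b_i|^p$. For $\zeta,\zeta'\in\R^2$, put $V(\zeta)=\|\zeta\|^{p/2-1}\zeta$ and $\rho(\zeta,\zeta')=\|V(\zeta)-V(\zeta')\|^2$. Then $\sqrt\rho$ is a metric, and
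\begin{equation}\label{eq:V}
\rho(\zeta,\zeta')\asymp(\|\zeta\|+\|\zeta'\|)^{p-2}\|\zeta-\zeta'\|^2\asymp\gamma_p(\|\zeta\|,\|\zeta-\zeta'\|).
\end{equation}
To check the first comparison, fix the norms $a=\|\zeta\|$ and $a'=\|\zeta'\|$. Both sides are affine in the cosine of the angle between the vectors. At the two extreme angles, the claim is the elementary relation $|a^{p/2}\pm a'^{\,p/2}|\asymp(a+a')^{p/2-1}|a\pm a'|$.

Define the state of the row at time $\tau$, and two variants of it, by
\[
\zeta_\tau=(u_\tau^{(i)}-b_i,\ w_\tau^{(i)}),\qquad
\zeta_\tau^*=(\ip{a_i}{x^*}-b_i,\ w_\tau^{(i)}),\qquad
\zeta_\tau^+=(u_\tau^{(i)}-b_i,\ w_{\tau+1}^{(i)}).
\]
Suppressing the dependence of $\rho$ and $\zeta$ on $i$, set
\[
\cV=\E\sum_i\Big[\sum_{\tau=1}^T\rho(\zeta_\tau^*,\zeta_\tau)+\Lambda\sum_{\tau=1}^T\rho(\zeta_\tau^+,\zeta_\tau)+\Lambda\sum_{[s,t]\in\cI}\rho(\zeta_s,\zeta_t)\Big].
\]
We claim that
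\begin{equation}\label{eq:Vbound}
\cV\lesssim\cD+mT\cH .
\end{equation}
First consider a change in the first coordinate, from $u_t$ to some $x$, and let $\Delta=|x^{(i)}-u_t^{(i)}|$. Between $u_t^{(i)}+\theta w_t^{(i)}$ and $x^{(i)}+\theta w_t^{(i)}$, we have $\phi_i''\ge(p-1)(2\|\zeta_t\|+\Delta)^{p-2}$. So~\eqref{eq:V} gives
\[
\sum_i\rho\big((x^{(i)}-b_i,w_t^{(i)}),\zeta_t\big)\lesssim D_t(x).
\]
Next, by~\eqref{eq:V}, changing only the second coordinate from $w_s^{(i)}$ to $w_t^{(i)}$ costs at most $C\gamma_p(|w_s^{(i)}|,|w_t^{(i)}-w_s^{(i)}|)$ in $\rho$. Passing through the point $(u_s^{(i)}-b_i,w_t^{(i)})$, we get
\[
\sum_i\rho(\zeta_s,\zeta_t)\lesssim D_t(u_s)+\Gamma(w_s,w_t-w_s).
\]
Likewise $\sum_i\rho(\zeta^*_\tau,\zeta_\tau)\lesssim D_\tau(x^*)$ and $\sum_i\rho(\zeta^+_\tau,\zeta_\tau)\lesssim\Gamma(w_\tau,h_\tau)$. Lemma~\ref{lem:walk} now proves~\eqref{eq:Vbound}.

Let $O_t=\max_{\tau,\tau'\in I_t}\rho(\zeta_\tau,\zeta_{\tau'})$. Each integer in $I_t$ is joined to the left endpoint of $I_t$ by at most $m$ distinct members of $\cI$ contained in $I_t$. By the Cauchy--Schwarz inequality, $O_t$ is at most $4m$ times the sum of $\rho(\zeta_s,\zeta_{s'})$ over all members $[s,s']\subseteq I_t$ of $\cI$. Each member of $\cI$ lies in at most $m$ of the intervals $I_t$. Hence
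\begin{equation}\label{eq:osc}
\Lambda\,\E\sum_i\sum_{t=1}^TO_t\le4m^2\cV .
\end{equation}

\paragraph{Step 3: the variance of each row.}
Write $r_t=\sum_ir_{t,i}a_i$. Fix $i$ and $t$, and let $s=t-\ell(t)$. Let $\bar\zeta_t=(y,\xi)$ be whichever of $\zeta_s,\zeta_t$ has the larger norm, and set
\[
\alpha=\|\bar\zeta_t\|,\qquad\Delta=\|\zeta_t-\zeta_s\|\le2\alpha,\qquad n_t=\alpha^{2-p}r_{t,i}^2 .
\]
If $\Delta=0$ then $r_{t,i}=0$, so assume $\Delta>0$. Given the past, $r_{t,i}$ is the average of $q$ independent centered copies of
\[
X=\phi_i'(u_t^{(i)}+\theta w_t^{(i)})-\phi_i'(u_s^{(i)}+\theta w_s^{(i)}).
\]
The two arguments differ by at most $\sqrt2\Delta$. Use the mean value theorem when $|y+\theta\xi|\ge3\Delta$, and~\eqref{eq:class} otherwise, to get
\[
|X|\lesssim(|y+\theta\xi|+\Delta)^{p-2}\Delta .
\]
In particular, $|r_{t,i}|\lesssim\alpha^{p-1}$ always. Let $\kappa=mT^{(3/2-p_{\min})_+}$. We show that
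\begin{equation}\label{eq:variance}
\alpha^{2-p}\,\E_\theta X^2\lesssim\kappa\big(\rho(\zeta_s,\zeta_t)+|\xi|^p/T\big).
\end{equation}
By~\eqref{eq:V}, $\rho(\zeta_s,\zeta_t)\asymp\alpha^{p-2}\Delta^2$. If $|y|\ge2|\xi|$, then $|y+\theta\xi|\ge\alpha/3$ and~\eqref{eq:variance} is immediate. Otherwise $|\xi|\ge\alpha/3$, so $y+\theta\xi$ lies in $[-2\alpha,2\alpha]$ and has density $O(1/\alpha)$. The bound on $|X|$ is increasing in $\Delta$, so we may replace $\Delta$ by $\bar\Delta=\max\{\Delta,\alpha/\sqrt T\}$. Then
\[
\E_\theta X^2\lesssim\frac{\bar\Delta^2}{\alpha}\int_{\bar\Delta}^{4\alpha}x^{2p-4}\,dx
\lesssim\kappa\,\alpha^{2p-4}\bar\Delta^2 .
\]
This integral is the source of the threshold $p=3/2$. Since $\bar\Delta^2\le\Delta^2+\alpha^2/T$ and $\alpha\le3|\xi|$, we obtain~\eqref{eq:variance}.

The intervals $[t-\ell(t),t]$ are distinct members of $\cI$, and $\sum_i|\xi|^{p_i}\le H(w_s)+H(w_t)$. Summing~\eqref{eq:variance} and using~\eqref{eq:calH} therefore gives
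\begin{equation}\label{eq:noise}
\Lambda\,\E\sum_i\sum_{t=1}^Tn_t\lesssim\frac\kappa q\,(\cV+\Lambda\cH).
\end{equation}

\paragraph{Step 4: absorbing the error.}
Let $\beta\in(0,1]$ and $B=\beta^{-1/(p_{\min}-1)}$. For every $x\ge0$,
\begin{equation}\label{eq:young}
|r_{t,i}|\,x\lesssim\beta\gamma_p(\alpha,x)+Bn_t .
\end{equation}
To see this, put $\Xi=\beta^{-1/(p-1)}\le B$. If $x>\Xi\alpha$, then $|r_{t,i}|x\lesssim\alpha^{p-1}x\le\beta x^p\le2\beta\gamma_p(\alpha,x)$. Otherwise $\gamma_p(\alpha,x)\ge(2\Xi\alpha)^{p-2}x^2$. In that case the inequality of arithmetic and geometric means gives~\eqref{eq:young}, because $\Xi^{2-p}/\beta=\Xi$.

Now take $\tau\in I_t$ and any $\zeta\in\R^2$. Bound $\|\zeta-\zeta_\tau\|$ by $\|\zeta-\bar\zeta_t\|+\|\zeta_\tau-\bar\zeta_t\|$, and apply~\eqref{eq:young} and~\eqref{eq:V} to both terms. Since $\rho(\zeta_\tau,\bar\zeta_t)\le O_t$,
\begin{equation}\label{eq:product}
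|r_{t,i}|\,\|\zeta-\zeta_\tau\|\lesssim\beta\rho(\zeta,\zeta_\tau)+\beta O_t+Bn_t .
\end{equation}
This holds for every outcome of the randomness, so no independence between $r_t$ and later iterates is needed.

Expand the inner products in~\eqref{eq:Edecomp} over the rows. Each resulting product is bounded by~\eqref{eq:product}:
\begin{itemize}
\item the at most $T=4m\Lambda$ terms $x^*-u_\tau$ have weight $1$, and we take $\zeta=\zeta_\tau^*$;
\item the at most $m$ terms $u_\tau-u_{\tau'}$ have weight $\Lambda$, and we take $\zeta=\zeta_{\tau'}$, for which $\rho(\zeta,\zeta_\tau)\le O_t$;
\item the at most two terms $h_\tau$ have weight $\Lambda/2$, and we take $\zeta=\zeta_\tau^+$.
\end{itemize}
A given $\tau$ belongs to at most $m$ windows $W_t$, and it equals $t$ or $t+\ell(t)$ for at most $m$ values of $t$. Using~\eqref{eq:osc}, \eqref{eq:noise} and then~\eqref{eq:Vbound},
\[
\cE\lesssim\beta m\cV+m\Lambda\,\E\sum_i\sum_{t=1}^T(\beta O_t+Bn_t)
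\lesssim\Big(\beta m^3+\frac{mB\kappa}{q}\Big)(\cD+mT\cH).
\]
Choose $\beta$ to be a sufficiently small multiple of $m^{-3}$, depending on $p_{\min}$. The assumed lower bound on $q$ then gives $\cE\le\frac12(\cD+mT\cH)$. \qed

\subsection{Proof of the Lower Bound (Theorem~\ref{thm:lower})}
We may assume $x_0=0$ and $n:=\lfloor K/20\rfloor\ge2$. By conditioning on its internal randomness, we may also assume that the method is deterministic.

\paragraph{The instances.}
Let $n'=4n(N+1)$ and $d=nn'$, and identify $\R^d$ with the $n\times n'$ matrices. Let $Q\in\R^{n\times n}$ be the difference matrix, with $(Qx)_1=x_1$ and $(Qx)_k=x_k-x_{k-1}$ for $k\ge2$. It acts on $\R^d$ by left multiplication, and $\|Q\|\le2$. Let $\mathbf e_k$ denote the coordinate vectors of $\R^n$. Fix a unit vector $y\in\R^{n'}$ and put $X_0=Rn^{-1/2}\mathbf e_1y^T$. For independent Haar orthogonal maps $U_1,U_2$ of $\R^d$, set
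\[
A=U_1QU_2^T,\qquad b=U_1X_0,\qquad f_j(x)=M_j2^{-p_j}\,\E_\sigma|\ip{\sigma}{Ax-b}|^{p_j},
\]
where $\sigma$ is uniform on $\{\pm1\}^d$. Each $f_j$ has the form $\|A_jx-b_j\|_{p_j}^{p_j}$ with $2^d$ rows. By Khintchine's inequality, $\|z\|/\sqrt3\le(\E_\sigma|\ip{\sigma}{z}|^p)^{1/p}\le\|z\|$ for $p\in[1,2]$. So~\eqref{eq:class} holds, and
\begin{equation}\label{eq:Flower}
F(x)\ge\omega\big(\|Ax-b\|/(2\sqrt3)\big).
\end{equation}
Since $Q\mathbf 1=\mathbf e_1$, the point $x^*=U_2(Rn^{-1/2}\mathbf 1y^T)$ has $F(x^*)=0$ and $\|x^*\|=R$. The vector $b$ determines the $b_j$, and a product with $A_j$ or $A_j^T$ can be simulated by one with $A$ or $A^T$. So it suffices to consider methods that are given $b$ and multiply by $A$ and $A^T$.

\paragraph{Revealing the rotations.}
We generate $U_1$ and $U_2$ as they are needed. For each $U\in\{U_1,U_2\}$, keep a subspace $\mathcal X_U$ on which $U$ has been fixed. Given the past, $U$ is uniform among the orthogonal extensions of this restriction. The following two operations preserve that property.
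\begin{itemize}
\item To apply $U$ to a matrix outside $\mathcal X_U$, add the matrix to $\mathcal X_U$. Send the new orthogonal direction to a uniform unit vector orthogonal to the previous image.
\item To apply $U^T$ to a vector outside $U\mathcal X_U$, draw a fresh standard Gaussian matrix. Its normalized projection onto $\mathcal X_U^\perp$ is the preimage of the new orthogonal direction. Add the Gaussian matrix to $\mathcal X_U$.
\end{itemize}
Begin by applying $U_1$ to $X_0$. In each round, first compute the preimages of all queries. Then multiply them by $Q$ or $Q^T$ and apply the other rotation. At the end, compute the preimage $X=U_2^T\hat x$ of the output $\hat x$.

This uses at most $N+1$ Gaussian matrices, which we draw in advance. Their rows span a uniformly random subspace of $\R^{n'}$ of dimension $n(N+1)=n'/4$. Let $\hat y$ be the unit vector along the projection of $y$ onto the orthogonal complement of this subspace. Then $\E[1-\ip{y}{\hat y}^2]=1/4$. By Markov's inequality, $\ip{y}{\hat y}\ge1/\sqrt2$ with probability at least $1/2$.

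\paragraph{The error after few rounds.}
Every Gaussian matrix $Z$ satisfies $Z\hat y=0$, and $X_0\hat y$ is a multiple of $\mathbf e_1$. Both $Q$ and $Q^T$ map $\operatorname{span}\{\mathbf e_1,\dots,\mathbf e_k\}$ into $\operatorname{span}\{\mathbf e_1,\dots,\mathbf e_{k+1}\}$. By induction, after $t$ rounds every $Y\in\mathcal X_{U_1}+\mathcal X_{U_2}$ has $Y\hat y\in\operatorname{span}\{\mathbf e_1,\dots,\mathbf e_{t+1}\}$. The same holds for $X$. Since $t\le n-2$, the last coordinate of $X\hat y$ is zero, which means $\mathbf 1^TQX\hat y=0$. Therefore
\[
\|A\hat x-b\|\ge\|(QX-X_0)\hat y\|\ge\frac{|\mathbf 1^T(QX-X_0)\hat y|}{\sqrt n}=\frac{R\,\ip{y}{\hat y}}{n}.
\]
With probability at least $1/2$, inequality~\eqref{eq:Flower} now gives $F(\hat x)\ge\omega(R/(5n))\ge\omega(4R/K)\ge4\epsilon$. Since $F\ge0=\Phi_*$, the expected gap is at least $2\epsilon$. \qed

\end{document}
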